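\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\G}[1]{\Gamma\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Martingale dimension of Sierpi\'nski carpets]{Rigidity of conformal functions and martingale dimension of generalized Sierpi\'nski carpets}
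\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A80, 31C25, 31E05, 60G44, 60J60}
\keywords{Sierpi\'nski carpet, Menger sponge, energy measures, martingale dimension, weak derivative, boundary Harnack principle}

\begin{document}

\begin{abstract}
We prove that Brownian motion on every generalized Sierpi\'nski carpet, in every ambient dimension, has \emph{martingale dimension one}. Equivalently, all energy measures are described by one scalar weak derivative. This was known when the spectral dimension is less than two, a condition that already fails for the Menger sponge. The main step is to show that a complex harmonic function whose square is harmonic must be locally constant. We deduce that gradients of harmonic functions align exponentially fast, and that in dimension at least three no anisotropic self-similar Dirichlet form is comparable to the canonical one.
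\end{abstract}

\maketitle

\section{Introduction}

This paper determines the dimension of the first-order calculus on the \emph{generalized Sierpi\'nski carpets} of Barlow and Bass \cite{BB}. We first explain the problem on the best-known three-dimensional example.

\begin{example}
Divide the unit cube of $\R^3$ into $27$ equal cubes, keep the $20$ that meet an edge, and iterate. The limit $K$ is the \emph{Menger sponge}. It carries a canonical Dirichlet form $(\sE,\sF)$, whose diffusion is called Brownian motion on $K$ \cite{BB,BBKT}. The spectral dimension $d_s$ lies strictly between $2$ and $3$. A theorem of Hino \cite{Hino13} therefore implies that there are at most two independent ``directions of differentiation'' at almost every point. It does not decide between one and two.
\end{example}

The general carpet is obtained in the same way from a symmetric pattern of cubes in $\R^d$, $d\ge2$; see Assumption \ref{ass}.

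\subsection{Martingale dimension}
Any $f,g\in\sF$ have a mutual \emph{energy measure} $\G{f,g}$, which replaces $\nabla f\cdot\nabla g\,dx$. Let $\nu$ be a measure with respect to which all energy measures are absolutely continuous. The \emph{martingale dimension} $d_m$ is the largest rank attained on a set of positive $\nu$-measure by a Gram matrix
\begin{equation}\label{eq:gram}
\left(\frac{d\G{f_i,f_j}}{d\nu}\right)_{i,j=1}^N,\qquad f_1,\dots,f_N\in\sF .
\end{equation}
By \cite[Theorem 3.4]{Hino10}, this is the number of martingales needed to represent every martingale additive functional of finite energy by stochastic integrals. On $\R^d$ it equals $d$.

Kusuoka \cite{Kusuoka} discovered that $d_m=1$ on Sierpi\'nski gaskets of any dimension. Hino extended this to nested fractals \cite{Hino08} and to post-critically finite sets \cite{Hino13}. For generalized Sierpi\'nski carpets he proved $d_m\le d_s$ \cite{Hino13}, which gives $d_m=1$ when $d_s<2$ and leaves the other carpets open. More recently, Murugan \cite{Murugan} constructed Laakso-type spaces with prescribed exponents and $d_m=1$, and Eriksson-Bique and Murugan \cite{EBM} proved that $d_m$ is finite under sub-Gaussian heat kernel estimates. On a class of Laakso-type fractals, Anttila, Eriksson-Bique and Shimizu \cite[Section 8]{AES} expressed all $p$-energy measures through a scalar \emph{weak derivative}, and based their singularity theorem for Sobolev spaces on it.

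\subsection{One-dimensionality of carpets}
The main result is the following.

\begin{theorem}[Martingale dimension]\label{thm:main}
Brownian motion on every generalized Sierpi\'nski carpet has martingale dimension one. That is,
\[
\left(\frac{d\G{f,g}}{d\nu}\right)^2=\frac{d\G{f,f}}{d\nu}\,\frac{d\G{g,g}}{d\nu}\quad\nu\text{-a.e.}\qquad\text{for all }f,g\in\sF .
\]
\end{theorem}

It is deduced from a rigidity theorem, which says that carpets have no holomorphic functions.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $\Omega$ be an open subset of a generalized Sierpi\'nski carpet. If $u:\Omega\to\C$ and $u^2$ are both harmonic, then $u$ is locally constant.
\end{theorem}

Three features of Theorem \ref{thm:main} deserve comment.

First, the exponents of the carpet play no role in the answer. Remove only the central cube from a fine subdivision of $[0,1]^d$. Then the Hausdorff and spectral dimensions are as close to $d$ as we wish, and still $d_m=1$.

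Second, the earlier examples with $d_m=1$ have either $d_s<2$ or an explicit description in terms of graphs or intervals. Here we have no formula for any non-constant harmonic function.

Third, the theorem gives every carpet a scalar weak derivative as in \cite{AES}, for $p=2$; see Corollary \ref{cor:WD}.

We prove two further results. For a Borel set $E$ put
\[
\Delta_{f,g}(E):=\bigl(\G{f,f}(E)\,\G{g,g}(E)-\G{f,g}(E)^2\bigr)^{1/2}.
\]
This is the area of the parallelogram spanned by the gradients of $f$ and $g$ on $E$.

\begin{theorem}[Exponential alignment]\label{thm:exp}
For each carpet there is $\theta<1$ with the following property. If $f,g$ are harmonic in a neighborhood of a cell $Q$, then $\sum_{Q'}\Delta_{f,g}(Q')=O(\theta^n)$, where $Q'$ ranges over the cells of level $n$ in $Q$.
\end{theorem}

The uniqueness theorem of Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} concerns forms invariant under all local symmetries. The fate of anisotropic forms on the planar carpet was studied by Barlow, Hattori, Hattori and Watanabe \cite{BHHW}. In the next theorem no symmetry is assumed.

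\begin{theorem}[Absence of anisotropy]\label{thm:iso}
Let $(\sE',\sF)$ be a strongly local Dirichlet form on a carpet with $C^{-1}\sE\le\sE'\le C\sE$. Then its energy measures are $\Gamma'=a\,\Gamma$ for a scalar function $a$. If $d\ge3$ and $\sE'$ satisfies the self-similarity identity \eqref{eq:ss}, then $a$ is constant.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main} (Outline)}
Suppose $d_m\ge2$. A blow-up argument of Hino \cite{Hino13} gives a non-constant complex harmonic function $u$ with $\G{u,u}=0$. We call such functions \emph{conformal}.

We study $u$ at a vertex surrounded by $2^d$ cells, which we take as the origin. The group $W$ of signed permutations acts near this vertex. The boundary Harnack principle \cite{Lierl,BM,Chen} provides homogeneous harmonic functions $\psi_1,\dots,\psi_d$, where $\psi_i$ has the sign of $x_i$. We show that
\[
u=u^W+c_1\psi_1+\dots+c_d\psi_d+\text{lower order terms},
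\]
where $u^W$ is the average of $u$ over $W$, and that the vertex can be chosen so that $c\ne0$.

The difficulty is the term $u^W$. In $\R^d$ it vanishes to second order, but on a fractal we know no reason why it should not dominate the $\psi_i$. Conformality removes it. Since $u(x)$ and $u(-x)$ are both conformal, any blow-up $g$ of a non-negligible $u^W$ satisfies $\G{g,\psi_i}=0$ for every $i$. The map $(\psi_1,\dots,\psi_d)$ vanishes only at the origin, so it yields a cutoff function orthogonal to $g$. This forces $g$ to be constant, a contradiction.

Hence $\sum c_i\psi_i$ is conformal. Its images under $W$ are conformal too, and this makes the Gram matrix of $\psi_1,\dots,\psi_d$ a multiple of the identity. Thus $d_m\ge d$, whereas Hino's bound gives $d_m\le d_s<d$.

\subsection{The full cube}
The cube $[0,1]^d$ has all the symmetries of a carpet, and its martingale dimension is $d$. This is consistent with the argument above, in which $\psi_i=x_i$ for the cube. What the symmetries prove is the alternative that $d_m=1$ or $d_m\ge d$. The holes enter the proof of Theorem \ref{thm:main} only through $d_s<d$.

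\subsection{Organization of the paper}
Section \ref{sec:prelim} collects definitions and known results, and Section \ref{sec:geom} contains the geometry of carpets that we need. The expansion of harmonic functions at a vertex is developed in Section \ref{sec:pot}. Theorem \ref{thm:rigid} is proved in Section \ref{sec:rigid}. Section \ref{sec:mart} contains the proofs of the other theorems and some open problems.

\section{Preliminary}\label{sec:prelim}

\subsection{Generalized Sierpi\'nski carpets}
Fix integers $d\ge2$, $L\ge3$ and a non-empty set $S\subsetneq\{0,\dots,L-1\}^d$. Put $F_i(x):=(x+i)/L$ and $P:=\bigcup_{i\in S}F_i([0,1]^d)$. We impose the standard conditions of \cite{BB,BBKT}.

\begin{assumption}\label{ass}
The set $P$ has the following properties.
\begin{enumerate}
\item \textup{\textbf{(Symmetry)}} It is invariant under all isometries of $[0,1]^d$.
\item \textup{\textbf{(Connectedness)}} Its interior is connected.
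\item \textup{\textbf{(Non-diagonality)}} For $n\ge1$ and $z\in L^{-n}\Z^d$, the interior of $P\cap(z+[-L^{-n},L^{-n}]^d)$ is empty or connected.
\item \textup{\textbf{(Borders included)}} It contains the edges of $[0,1]^d$.
\end{enumerate}
\end{assumption}

The \emph{generalized Sierpi\'nski carpet} is the non-empty compact set $K$ with $K=\bigcup_{i\in S}F_i(K)$. It carries the Euclidean metric and the self-similar probability measure $\mu$. Its dimension is $d_f=\log|S|/\log L<d$. Balls and open sets are taken in $K$.

A \emph{cell of level $n$} is a set $F_w(K)$, where $w\in S^n$ and $F_w:=F_{w_1}\circ\dots\circ F_{w_n}$. It is the intersection of $K$ with the cube $F_w([0,1]^d)$, and it contains the edges of that cube. By the faces and vertices of a cell we mean those of its cube. Two cells of the same level are \emph{adjacent} if they share a $(d-1)$-dimensional face. They are then mirror images of each other.

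\subsection{The Dirichlet form}
Let $(\sE,\sF)$ be the canonical strongly local regular Dirichlet form on $L^2(K,\mu)$. We refer to \cite{FOT} for the general theory. Energy measures are normalized by $\G{f,g}(K)=\sE(f,g)$, and they obey the Leibniz and chain rules. We extend $\sE$ and $\Gamma$ \emph{bilinearly} to complex functions and write $\G f:=\G{f,f}$. Functions are real unless stated otherwise.

For an open set $\Omega$, let $\sC(\Omega)$ be the space of continuous functions that are locally in $\sF$, and $\sC_c(\Omega)$ the subspace of those with compact support. A function $f$ that is locally in $\sF$ is \emph{harmonic} in $\Omega$ if $\sE(f,\varphi)=0$ for all $\varphi\in\sC_c(\Omega)$. We use the following known results.

\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} The form is invariant under the isometries of the cube. A continuous $f$ is in $\sF$ if and only if every $f\circ F_i$ is. For some $\rho>0$ we then have
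\begin{equation}\label{eq:ss}
\sE(f,f)=\rho\sum_{i\in S}\sE(f\circ F_i,f\circ F_i),
\end{equation}
and consequently $\G f=\rho\sum_i(F_i)_*\G{f\circ F_i}$. See \cite{BBKT,Hino13} and the summary in \cite[Section 2]{Kajino}.
\item\label{E2} Sub-Gaussian heat kernel estimates hold with a walk dimension $d_w\ge2$ \cite{BB,BBKT}. In particular, the elliptic Harnack inequality holds, harmonic functions are locally H\"older continuous, and
\[
\int_{B(x,r)}|f-f_{B(x,r)}|^2\,d\mu\le Cr^{d_w}\G f(B(x,Ar)).
\]
\item\label{E3} We have $d_m\le d_s:=2d_f/d_w$ \cite{Hino13}. In particular, $d_m<d$.
\item\label{E4} Energy measures do not charge the boundary of $[0,1]^d$ \cite[Proposition 4.15]{Hino13}. This is used only for Theorem \ref{thm:iso}.
\end{enumerate}
From now on $\nu$ is a \emph{minimal} energy-dominant measure \cite{Hino10}: its null sets are exactly those that are null for all energy measures.

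By \ref{E1}, membership in $\sC$ and energy measures can be computed cell by cell. Hence a similarity between open subsets of $K$ that maps small cells to cells preserves harmonic functions, and it preserves energy measures up to a constant factor.

\subsection{Harmonic functions}
The Poincar\'e and Harnack inequalities give, for $f$ harmonic in $B(x,Ar)$,
\begin{equation}\label{eq:osc}
\bigl(\osc_{B(x,r)}f\bigr)^2\le Cr^{d_w-d_f}\G f(B(x,Ar)).
\end{equation}
We use the maximum principle in its weak form. Suppose $f\in\sF$ is bounded and harmonic in an open set $V$ with $\overline V\neq K$, and $f\le0$ quasi-everywhere on $\partial V$. Then $f\le0$ in $V$.

\begin{lemma}\label{lem:cpt}
A locally bounded sequence of harmonic functions on $\Omega$ has a subsequence converging locally uniformly to a harmonic function. If harmonic functions $f_n,g_n$ converge locally uniformly to $f,g$, then $\G{f_n,g_n}\to\G{f,g}$ in total variation on compact sets.
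\end{lemma}

\begin{proof}
Equicontinuity follows from \ref{E2}. Testing a harmonic function $v$ against $\varphi^2v$ gives $\int\varphi^2\,d\G v\le4\int v^2\,d\G\varphi$. Applied to $v=f_n-f_k$, this shows that the convergence holds locally in energy. Both claims follow.
\end{proof}

\section{Geometry of carpets}\label{sec:geom}

\subsection{Full vertices}
We start with a consequence of non-diagonality.

\begin{lemma}\label{lem:chain}
Any two cells of the same level that contain a point $y$ are joined by a chain of adjacent cells containing $y$.
\end{lemma}

\begin{proof}
At level one, let $E$ be the open face of the grid $L^{-1}\Z^d$ that contains $y$. Apply non-diagonality at a point $z\in E$ whose box meets only the grid cubes containing $E$. At higher levels, join the two parents by induction. Use the level one case inside each parent, and pass to the next parent by the reflection in the common face, which fixes $y$.
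\end{proof}

\begin{definition}
A \emph{full vertex} is a common vertex of $2^d$ cells of the same level.
\end{definition}

\begin{lemma}\label{lem:full}
If $Q,Q'$ are adjacent cells, then the full vertices in the relative interior of their common face are dense in $Q\cap Q'$.
\end{lemma}

\begin{proof}
Each point of $Q\cap Q'$ lies in arbitrarily small adjacent subcells of $Q$ and $Q'$. So it suffices to find one such vertex.

Suppose that $2^j$ subcells of $Q\cup Q'$ surround a face $E$ of codimension $j<d$. This holds for $j=1$. In one of these cells, take two consecutive children along an edge of $E$. They exist because borders are included. Together with their mirror images in the $j$ grid hyperplanes containing $E$, they are $2^{j+1}$ cells surrounding a face of codimension $j+1$ contained in $E$. At $j=d$ we get a full vertex. It is interior to the union of the two original cubes.
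\end{proof}

The model for a neighborhood of a full vertex is the \emph{star}
\[
Y:=\{x\in(-1,1)^d:(|x_1|,\dots,|x_d|)\in K\}.
\]
At a full vertex $v$ and for large $n$, the chart $x\mapsto v+L^{-n}x$ identifies $Y$ with an open subset of $K$. Thus harmonic functions and energy measures make sense on $Y$. Let $W$ be the group of signed permutations of the coordinates, and let $s_i\in W$ change the sign of $x_i$. Harmonicity on $Y$ is preserved by $W$. It is also preserved by $f\mapsto f(L^{-1}\cdot)$, because $L^{-1}Y=Y\cap(-1/L,1/L)^d$.

Put $\Sigma:=K\cap\{x_1=0\}$. Lemma \ref{lem:full} also shows that the half-star $Y\cap\{x_1\ge0\}$ is similar to an open subset of $K$, in such a way that $\{x_1=0\}$ corresponds to $\Sigma$.

\subsection{The complement of a face}
The next lemma is the hypothesis of the boundary Harnack principle.

\begin{lemma}\label{lem:unif}
The set $K\setminus\Sigma$ is a uniform domain. More precisely, any two of its points $x,y$ are joined by a curve of length at most $C|x-y|$, each point $z$ of which is within arc length $Cz_1$ of $x$ or of $y$.
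\end{lemma}

\begin{proof}
Call a vertex of a cell a \emph{top vertex} if it maximizes $x_1$ on the cell. Top vertices of equal or adjacent cells of level $n$ can be joined, along edges of these cells, by a path of length at most $CL^{-n}$ in $\{x_1\ge L^{-n}\}$.

Let $Q_n$ be nested cells of level $n$ containing $x$. The children of $Q_n$ are connected through adjacency. So a top vertex of $Q_{n+1}$ is joined to a top vertex of $Q_n$ by a path of length at most $CL^{-n}$ in $\{x_1\ge L^{-n-1}\}$. Concatenating these paths for $n\ge m$ gives a curve of length at most $CL^{-m}$ from $x$ to a top vertex of $Q_m$. Each point $z$ of this curve is within arc length $Cz_1$ of $x$. Do the same for $y$.

Choose $m\ge0$ with $L^{-m}$ comparable to $|x-y|$, so that the two cells of level $m$ have a common point. Join their top vertices using Lemma \ref{lem:chain}.
\end{proof}

\section{Potential theory at a vertex}\label{sec:pot}

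\subsection{Dirichlet functions}
A \emph{Dirichlet function} on an open set $\Omega\subseteq K$ is a function in $\sC(\Omega)$ that vanishes on $\Sigma$ and is harmonic in $\Omega\setminus\Sigma$. It is \emph{positive} if it is positive off $\Sigma$. A harmonic function on $Y$ that is odd in $x_1$ restricts to a Dirichlet function on the half-star.

\begin{lemma}\label{lem:h}
There is a harmonic function $h$ on $Y$ that has the sign of $x_1$, is odd in $x_1$, and is invariant under the elements of $W$ preserving $x_1$. Its restriction to $K\cap[0,1)^d$ extends to a positive Dirichlet function on $K\cap\{x_1<1\}$.
\end{lemma}

\begin{proof}
Minimize the energy among $f\in\sF\cap C(K)$ with $f=0$ on $\{x_1=0\}$ and $f=1$ on $\{x_1=1\}$. By truncation and averaging, there is a minimizing sequence with values in $[0,1]$ that is invariant under the symmetries preserving $x_1$ and satisfies $f(1-x_1,x')=1-f(x_1,x')$. By the parallelogram law and the Poincar\'e inequality, it converges in $\sF$ to some $h$. We have $\sE(h,\varphi)=0$ for every continuous $\varphi\in\sF$ vanishing on both faces.

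Extend the sequence and its limit to $Y$, oddly in $x_1$ and evenly in the other variables. For $\varphi\in\sC_c(Y)$, the function $\sum_{\epsilon\in\{\pm1\}^d}\epsilon_1\varphi(\epsilon_1x_1,\dots,\epsilon_dx_d)$ on $K$ vanishes on both faces. Hence $h$ is harmonic on $Y$, and so continuous there. By its symmetries it is continuous on $K$, with values $0$ and $1$ on the two faces. Its zero set in the connected set $K\setminus\Sigma$ is closed, and it is open by the Harnack inequality. So it is empty.
\end{proof}

By Lemma \ref{lem:unif} and \ref{E2}, the scale-invariant boundary Harnack principle for uniform domains applies. See Chen \cite{Chen}, and also Lierl \cite{Lierl} and Barlow--Murugan \cite{BM}. It reads as follows.

\begin{theorem}[Boundary Harnack principle]\label{thm:BHP}
There are $A,C,r_0$ such that the following holds for $y\in\Sigma$ and $r\le r_0$. Let $f,g\ge0$ be locally in $\sF$ on $B(y,Ar)$, harmonic off $\Sigma$, and zero quasi-everywhere on $\Sigma$. Then
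\[
f(z)g(z')\le Cf(z')g(z)\qquad\text{for all }z,z'\in B(y,r)\setminus\Sigma .
\]
\end{theorem}

\begin{lemma}\label{lem:ratio}
Let $f,g$ be Dirichlet functions on $\Omega$, with $g$ positive. Then $f/g$ extends continuously to $\Omega$, and it is H\"older continuous at each point of $\Omega\cap\Sigma$. If $f$ is positive, so is the extension.
\end{lemma}

\begin{proof}
Let $B$ be a small ball centered at $y\in\Omega\cap\Sigma$. Let $H$ be the harmonic function in $B\setminus\Sigma$ with boundary values $|f|$. Then $|f|\le H$, and $H\le Cg$ near $y$ by Theorem \ref{thm:BHP}. So $f/g$ is bounded near $y$.

Let $a\le b$ be its infimum and supremum on $B(y,Ar)\setminus\Sigma$. Compare each of $f-ag$ and $bg-f$ with $g$ by Theorem \ref{thm:BHP}. This shows that the oscillation of $f/g$ on $B(y,r)\setminus\Sigma$ is at most $(1-c)(b-a)$, with $c>0$ fixed. Iteration gives the first claim. The last claim is immediate from Theorem \ref{thm:BHP}.
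\end{proof}

The boundary value of $f/h$ serves as a normal derivative. When it vanishes, there is no flux through the face.

\begin{lemma}\label{lem:flat}
Let $f$ be a Dirichlet function on $\Omega\subseteq K\cap\{x_1<1\}$. If $f/h=0$ on a dense subset of $\Omega\cap\Sigma$, then $f$ is harmonic on all of $\Omega$.
\end{lemma}

\begin{proof}
Let $0\le\varphi\in\sC_c(\Omega)$. We first show that $\sE(g,\varphi)\le0$ for a Dirichlet function $g\ge0$. Let $\chi$ be smooth and non-decreasing, with $\chi=0$ near $0$ and $\chi=1$ on $[\delta,\infty)$. Testing $g$ against $\chi(g)\varphi$ gives
\[
\int\chi(g)\,d\G{g,\varphi}=-\int\chi'(g)\varphi\,d\G g\le0 .
\]
Now let $\delta\to0$, and recall that $\G g$ does not charge $\{g=0\}$ \cite[Theorem I.7.1.1]{BH}.

Next, $\sE(g,\varphi)$ does not change if $\varphi$ is multiplied by a cutoff equal to $1$ near $\Sigma\cap\supp\varphi$. So it is enough that $g\ge0$ near that set. By Lemma \ref{lem:ratio}, this holds for $g=\varepsilon h\pm f$ and every $\varepsilon>0$. Hence $|\sE(f,\varphi)|\le\varepsilon|\sE(h,\varphi)|$, and we let $\varepsilon\to0$.
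\end{proof}

\subsection{Coordinate functions}
We now construct the substitutes for the Euclidean coordinates.

\begin{proposition}\label{prop:psi}
There are $\lambda>0$ and a harmonic function $\psi_1$ on $Y$, with the sign and the symmetries of $h$, such that $\psi_1(x/L)=\lambda\psi_1(x)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ratio}, $q(x):=h(x/L)/h(x)$ is positive and continuous on $Y$ and H\"older continuous at $0$. Put $\lambda:=q(0)$. Then
\[
\lambda^{-n}h(L^{-n}x)=h(x)\prod_{j=0}^{n-1}\frac{q(L^{-j}x)}{\lambda},
\]
and the product converges locally uniformly to a positive function. The limit $\psi_1$ is harmonic by Lemma \ref{lem:cpt}.
\end{proof}

Define $\psi_i$ by interchanging $x_1$ and $x_i$, and put $\psi_c:=\sum_ic_i\psi_i$ for $c\in\C^d$. Then $\psi_c\circ\sigma=\psi_{\sigma^{-1}c}$ for $\sigma\in W$. For a function $f$ defined near the origin of $Y$, write
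\[
T_nf:=\lambda^{-n}f(L^{-n}\cdot),\qquad f^W:=\frac1{|W|}\sum_{\sigma\in W}f\circ\sigma .
\]
Convergence of functions on $Y$ always means locally uniform convergence. If $f$ is harmonic near $0$, Lemma \ref{lem:ratio} allows us to define the \emph{vertex gradient} $\partial f\in\R^d$ by
\[
\partial_if:=\lim_{x\to0}\frac{f(x)-f(s_ix)}{2\psi_i(x)} .
\]
Since $T_n\psi_i=\psi_i$, we have
\begin{equation}\label{eq:odd}
T_n\bigl(\tfrac12(f-f\circ s_i)\bigr)\to(\partial_if)\,\psi_i .
\end{equation}
Functions like $x_1^2-x_2^2$ are not seen by \eqref{eq:odd}. The next lemma shows that they are of lower order.

\begin{lemma}\label{lem:cone}
Let $f$ be harmonic near $0$ and even in $x_1$ and $x_2$. Suppose that it changes sign when $x_1$ and $x_2$ are interchanged. Then $T_nf\to0$.
\end{lemma}

\begin{proof}
The function $f$ vanishes on $\{|x_1|=|x_2|\}$. By symmetry it suffices to estimate it on the cone $Z:=Y\cap\{x_1>|x_2|\}$. We may assume that $f$ is harmonic on $Y$. Put $V:=L^{-1}Y\cap\{x_1>0\}$.

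Let $H$ be the harmonic function in $V$ with boundary values $|f|1_Z$. The maximum principle gives $|f|\le H$ on $V\cap Z$, and Theorem \ref{thm:BHP} gives $H\le C\psi_1$ near $0$. After replacing $f$ by a multiple of some $T_nf$, we may therefore assume
\begin{equation}\label{eq:cone}
|f|\le\psi_1\quad\text{on }Z .
\end{equation}

By Lemma \ref{lem:unif}, all points of $V$ near $0$ lie in one component $V_0$ of $V$. For large $k$, this component contains the point $L^{-k}(1,2,0,\dots,0)$, which is not in $\overline Z$. Fix a ball $B$ with $\overline B\subseteq V_0\setminus\overline Z$, and let $g$ be the Green potential of $1_B$ in $V$. It is bounded, harmonic in $V\setminus\overline B$, zero quasi-everywhere on $\partial V$, and positive on $V_0$.

The maximum principle in $V\setminus\overline B$ gives $\delta g\le\psi_1$ on $V$ for some $\delta>0$. Now $\psi_1-\delta g$ is harmonic in $V\cap Z$. It dominates $|f|$ on the boundary of this set, because $f=0$ on $\partial Z$ and $g=0$ on $\partial V$. Hence
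\[
|f|\le\psi_1-\delta g\quad\text{on }V\cap Z .
\]
By Theorem \ref{thm:BHP}, $g\ge c\psi_1$ near $0$ in $V$. So there are $m$ and $\tau\in(0,1)$, independent of $f$, such that $|f|\le\tau\psi_1$ on $L^{-m}Z$. In other words, $\tau^{-1}T_mf$ again satisfies \eqref{eq:cone}. Iteration proves the lemma.
\end{proof}

\begin{proposition}[Expansion at a vertex]\label{prop:exp}
If $f$ is harmonic near $0$, then $T_n(f-f^W)\to\psi_{\partial f}$.
\end{proposition}

\begin{proof}
Put $E_if:=\frac12(f+f\circ s_i)$ and $f_e:=E_1\cdots E_df$. Then
\[
f-f_e=\sum_{i=1}^dE_1\cdots E_{i-1}(f-E_if).
\]
Since $E_j\psi_i=\psi_i$ for $j\ne i$, \eqref{eq:odd} gives $T_n(f-f_e)\to\psi_{\partial f}$. Lemma \ref{lem:cone} gives $T_n(f_e-f_e\circ\sigma)\to0$ when $\sigma$ is a transposition, and hence when $\sigma$ is any permutation. Averaging over permutations yields $T_n(f_e-f^W)\to0$.
\end{proof}

\subsection{Non-vanishing of the vertex gradient}
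Through the charts of Section \ref{sec:geom}, a harmonic function on $K$ has a gradient $\partial f(v)$ at each full vertex $v$ of its domain. A change in the level of the chart only multiplies it by a power of $\lambda$.

\begin{proposition}\label{prop:nonzero}
Let $f$ be harmonic on an open set $\Omega\subseteq K$. If $\partial f(v)=0$ at every full vertex $v\in\Omega$, then $f$ is locally constant.
\end{proposition}

\begin{proof}
Fix a level $n$. We claim that for each cell $F_w(K)$ of this level, $f\circ F_w$ is harmonic on the open subset $F_w^{-1}(\Omega)$ of $K$. The content of the claim is that harmonicity extends to the boundary of the cube. It implies the proposition: if $F_w(K)\subseteq\Omega$, then testing $f\circ F_w$ against itself shows that it is constant.

Harmonicity is a local property, so we prove the claim near $F_w^{-1}(y)$ for each $y\in\Omega\cap F_w(K)$. We use induction on the number $j$ of hyperplanes of the level $n$ grid through $y$. The case $j=0$ is trivial. Let $j\ge1$, and let $E$ be the intersection of these hyperplanes.

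Let $Q_1,\dots,Q_N$ be the cells of level $n$ containing $y$. Write $Q_k=\sigma_k(Q_1)$, where $\sigma_k$ is a product of reflections in the hyperplanes through $y$. Put $f_k:=f\circ\sigma_k$ on $Q_1$ near $y$. We regard $Q_1$ as a copy of $K$, and harmonicity below refers to this copy. By the induction hypothesis, each $f_k$ is harmonic near $y$ outside $E$.

Suppose $Q_k$ and $Q_l$ are adjacent across a hyperplane $\Pi\supseteq E$. Then $f_k-f_l$ vanishes on $\Pi$ and is harmonic off $\Pi$. So it is a Dirichlet function near $y$ for the face $Q_1\cap\Pi$, which we identify with $\Sigma$. Let $v\in\Omega$ be a full vertex in the relative interior of the common face of $Q_k$ and $Q_l$. Near $\sigma_k^{-1}v$, the function $f_k-f_l$ corresponds to $f$ minus its reflection in $\Pi$. Since $\partial f(v)=0$, Lemma \ref{lem:ratio} shows that $(f_k-f_l)/h$ vanishes at $\sigma_k^{-1}v$. These points are dense in the face near $y$, by Lemma \ref{lem:full}. By Lemma \ref{lem:flat}, $f_k-f_l$ is harmonic near $y$. By Lemma \ref{lem:chain}, the same then holds for all $k,l$.

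Finally, $\sum_kf_k$ is harmonic near $y$. Indeed, let $\varphi$ be a test function on $Q_1$ supported near $y$. The function equal to $\varphi\circ\sigma_k^{-1}$ on each $Q_k$, and to zero elsewhere, belongs to $\sC_c(\Omega)$, and we may test $f$ against it. Since the sum and all the differences are harmonic, so is each $f_k$.
\end{proof}

\section{Rigidity of conformal functions}\label{sec:rigid}

\begin{definition}
A complex harmonic function $u$ is \emph{conformal} if $\G u=0$.
\end{definition}

For harmonic $u$ we have $\sE(u^2,\varphi)=-2\int\varphi\,d\G u$. So $u$ is conformal exactly when $u^2$ is harmonic too. By Lemma \ref{lem:cpt}, locally uniform limits of conformal functions are conformal. The results of Section \ref{sec:pot} extend to complex functions by linearity.

\subsection{The symmetric part}
We need two lemmas to control the term $u^W$.

\begin{lemma}\label{lem:orth}
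There is $m\ge1$ with the following property. If $g$ is harmonic on $Y$ and $\G{g,\psi_i}=0$ for all $i$, then $g$ is constant on $L^{-m}Y$.
\end{lemma}

\begin{proof}
We may assume that $g$ is real. The continuous function $\Psi:=\sum_i\psi_i^2$ vanishes only at the origin. Let $\varepsilon>0$ be its minimum on $Y\cap\{\max_i|x_i|=1/L\}$. Take a smooth $\chi\ge0$ with $\chi=1$ on $[0,\varepsilon/4]$ and $\chi=0$ on $[\varepsilon/2,\infty)$, and put
\[
\varphi:=\chi(\Psi)1_{L^{-1}Y}\in\sC_c(Y).
\]
The chain rule gives $\G{g,\varphi}=0$. Therefore
\[
0=\sE(g,g\varphi)=\int\varphi\,d\G g .
\]
So $\G g$ vanishes on a neighborhood of $0$ that does not depend on $g$. Now apply \eqref{eq:osc}.
\end{proof}

\begin{lemma}\label{lem:dich}
Let $u$ be a complex harmonic function on $Y$ with $u(0)=0$, and let $m$ be as in Lemma \ref{lem:orth}. Then one of the following holds.
\begin{enumerate}
\item\label{alt1} $T_nu\to\psi_{\partial u}$.
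\item\label{alt2} Along a subsequence, there are numbers $t_n>0$ with $t_n\to t\in[0,\infty)$ such that $t_nT_nu^W$ converges to a $W$-invariant harmonic function $g$ that is not constant on $L^{-m}Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta_n:=\sup_Y|T_nu^W|$, which is finite for $n\ge1$. If $\beta_n\to0$, then \eqref{alt1} holds by Proposition \ref{prop:exp}.

Otherwise there is a subsequence along which $\beta_{n+m}\ge c>0$ and $\beta_n\le C\beta_{n+m}$. Indeed, if $(\beta_n)$ is bounded, take indices $n+m$ realizing the upper limit. If it is unbounded, take indices $n+m$ at which it attains a new maximum. Put $t_n:=1/\beta_{n+m}$. The functions $t_nT_nu^W$ are bounded by $C$ and vanish at $0$, and the supremum of their modulus on $L^{-m}Y$ is $\lambda^m$. Lemma \ref{lem:cpt} gives \eqref{alt2}.
\end{proof}

\subsection{Proof of the rigidity theorem}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
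Suppose that a conformal function $u$ is not locally constant. By Proposition \ref{prop:nonzero}, its gradient is non-zero at some full vertex. Passing to a chart, we may assume that $u$ is conformal on $Y$, that $u(0)=0$, and that $c:=\partial u\in\C^d$ is non-zero.

We first exclude alternative \eqref{alt2} of Lemma \ref{lem:dich}. Put $r_n:=T_n(u-u^W)$ and $r_n'(x):=r_n(-x)$. By Proposition \ref{prop:exp}, $r_n\to\psi_c$ and $r_n'\to-\psi_c$. Since $u(x)$ and $u(-x)$ are conformal,
\[
\G{T_nu^W+r_n}=0=\G{T_nu^W+r_n'}.
\]
Subtracting and multiplying by $t_n$, we get
\[
2\,\G{t_nT_nu^W,\;r_n-r_n'}=t_n\bigl(\G{r_n'}-\G{r_n}\bigr).
\]
By Lemma \ref{lem:cpt}, the left side tends to $4\G{g,\psi_c}$. The right side tends to zero, because $t_n$ is bounded and both measures tend to $\G{\psi_c}$. Hence $\G{g,\psi_c}=0$. As $g$ is $W$-invariant, also $\G{g,\psi_{\sigma c}}=0$ for all $\sigma\in W$. The orbit of any non-zero vector spans $\C^d$, so $\G{g,\psi_i}=0$ for every $i$. By Lemma \ref{lem:orth}, $g$ is constant on $L^{-m}Y$, a contradiction.

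Thus $T_nu\to\psi_c$, and $\psi_c$ is conformal. So is $\psi_{\sigma c}$ for every $\sigma\in W$, that is,
\begin{equation}\label{eq:quad}
\sum_{i,j}b_ib_j\G{\psi_i,\psi_j}=0\qquad\text{for all }b\in Wc .
\end{equation}
Average \eqref{eq:quad} over the sign changes $\epsilon\in\{\pm1\}^d$, first with weight $1$ and then with weight $\epsilon_i\epsilon_j$. For all $b\in Wc$ we obtain
\begin{equation}\label{eq:two}
\sum_ib_i^2\G{\psi_i}=0\qquad\text{and}\qquad b_ib_j\G{\psi_i,\psi_j}=0\quad(i\ne j).
\end{equation}
Averaging the first identity over permutations gives $\sum_ic_i^2=0$. Hence $c$ has at least two non-zero entries, and the numbers $c_i^2$ are not all equal.

Fix $i\ne j$. Choosing $b$ with $b_ib_j\ne0$ gives $\G{\psi_i,\psi_j}=0$. Next choose $b$ with $b_i^2\ne b_j^2$, and subtract the first identity in \eqref{eq:two} from the one with $b_i$ and $b_j$ interchanged. This gives $\G{\psi_i}=\G{\psi_j}$. Therefore
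\[
\G{\psi_i,\psi_j}=\delta_{ij}\G{\psi_1}\qquad\text{on }Y,
\]
and this measure is non-zero. Multiplying the $\psi_i$ by a cutoff function, we obtain elements of $\sF$ whose Gram matrix \eqref{eq:gram} has rank $d$ on a set of positive measure. This contradicts \ref{E3}.
\end{proof}

\section{Martingale dimension}\label{sec:mart}

\subsection{Blow-ups}
The two lemmas of this subsection are a version of the blow-up argument in \cite{Hino13}.

\begin{lemma}\label{lem:dense}
There are open sets $O_n$ of full $\nu$-measure such that every $f\in\sF\cap C(K)$ is the limit in $\sF$ of functions $f_n$ harmonic in $O_n$.
\end{lemma}

\begin{proof}
Let $O_n$ be the complement in $K$ of a cubical grid of mesh $1/n$, translated so that its hyperplanes are $\nu$-null. Let $f_n$ be the harmonic function in $O_n$ that agrees with $f$ outside $O_n$. The maximum principle in each box gives $f_n\to f$ uniformly. Also $\sE(f_n,f_n)\le\sE(f,f)$. Hence $f_n\to f$ weakly in $\sF$ with convergence of norms, and so strongly.
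\end{proof}

For complex $u$, put $m_u:=\G{\operatorname{Re}u}+\G{\operatorname{Im}u}$. Like any Radon measure on $\R^d$, it satisfies
\begin{equation}\label{eq:lower}
\liminf_{r\to0}r^{-d}\,m_u(B(x,r))>0
\end{equation}
at $m_u$-almost every $x$.

\begin{lemma}\label{lem:blow}
Let $u$ be a complex harmonic function near a point $x$ satisfying \eqref{eq:lower}. Then there are an open set $\Omega\subseteq K$, radii $r_n\to0$, and maps $\Phi_n:\Omega\to B(x,r_n)$ with the following properties.
\begin{enumerate}
\item Each $\Phi_n$ is a dilation followed by a translation, maps $\Omega$ onto an open set, and maps small cells to cells.
\item For suitable $a_n>0$ and $b_n\in\C$, the functions $u_n:=a_nu\circ\Phi_n+b_n$ converge locally uniformly to a harmonic function that is not locally constant.
\item The energy measures of $u_n$ are the pull-backs of those of $u$, multiplied by a factor $\kappa_n\le C/m_u(B(x,r_n))$.
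\end{enumerate}
\end{lemma}

\begin{proof}
Put $s:=2\sqrt d$ and $R:=2As$, with $A\ge1$ as in \eqref{eq:osc}, and let $r_n:=2RL^{-n}$. By \eqref{eq:lower}, there are $C$ and infinitely many $n$ with $m_u(B(x,r_n))\le Cm_u(B(x,L^{-n}))$.

Let $v_n$ be a vertex of a cell of level $n$ containing $x$. Up to translation and dilation, the arrangement of the cells of level $n$ that meet $B(v_n,RL^{-n})$ takes only finitely many forms. Pass to a subsequence on which it is always the same. Let $\Phi_n$ identify the first ball $B(v,R\ell)$ of this subsequence with the later ones.

Choose $a_n,b_n$ so that $u_n(v)=0$ and $m_{u_n}(B(v,s\ell))=1$. Since $B(x,L^{-n})\subseteq B(v_n,sL^{-n})$, the bound on $\kappa_n$ follows. In particular, $m_{u_n}(B(v,R\ell))\le C$. By \eqref{eq:osc}, the $u_n$ are bounded on $\Omega:=B(v,2s\ell)$. By Lemma \ref{lem:cpt}, a subsequence converges on $\Omega$, and the limit has energy $1$ on $B(v,s\ell)$.
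\end{proof}

\subsection{Proof of the main theorem and the weak derivative}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly $d_m\ge1$. Suppose that $d_m\ge2$. Then the Gram matrix of some pair $f,g\in\sF$ is invertible on a set of positive $\nu$-measure. This is an open condition on the pair, since the matrix depends continuously on it in $L^1(\nu)$. By regularity and Lemma \ref{lem:dense}, we may assume that $f,g$ are harmonic in an open set $O$ of full measure.

Put $u:=f+ig$, and consider the density of the Gram matrix of $(f,g)$ with respect to $m_u$. By the Besicovitch differentiation theorem, it has a Lebesgue point $x\in O$ at which it is invertible and \eqref{eq:lower} holds. Replace $(f,g)$ by real linear combinations that make its value at $x$ a multiple of the identity. This changes $m_u$ only by a bounded factor. Since
\[
\G u=\G f-\G g+2i\G{f,g},
\]
we now have $|\G u|(B(x,r))=o\bigl(m_u(B(x,r))\bigr)$ as $r\to0$.

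The functions $u_n$ of Lemma \ref{lem:blow} therefore satisfy $|\G{u_n}|(\Omega)\to0$. By Lemma \ref{lem:cpt}, their limit is conformal. It is not locally constant, which contradicts Theorem \ref{thm:rigid}.
\end{proof}

By \cite[Proposition 2.7]{Hino10}, there is $f_0\in\sF$ such that $\G{f_0}$ is itself a minimal energy-dominant measure. We take $\nu=\G{f_0}$ from now on.

\begin{corollary}[Weak derivative]\label{cor:WD}
Put $D\langle f\rangle:=d\G{f,f_0}/d\nu$. Then
\[
\G{f,g}=D\langle f\rangle\,D\langle g\rangle\,\nu\qquad\text{for all }f,g\in\sF .
\]
\end{corollary}

\begin{proof}
The Gram matrix of $(f,g,f_0)$ has rank one, and its last diagonal entry is $1$.
\end{proof}

\subsection{Exponential alignment}
For a cell $Q$ of side length $\ell$, let $N(Q)$ be the set of points of $K$ whose $\ell^\infty$-distance to the cube of $Q$ is less than $\ell$. Up to similarity, there are finitely many pairs $(Q,N(Q))$. Let $\mathcal Q_k(Q)$ be the set of cells $k$ generations below $Q$. The sets $N(Q')$, $Q'\in\mathcal Q_k(Q)$, have overlap at most $3^d$. For $k\ge1$ they lie in a compact subset $E$ of $N(Q)$ that does not depend on $k$.

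\begin{proof}[Proof of Theorem \ref{thm:exp}]
The set function $\Delta_{f,g}$ is monotone. So, by iteration, it suffices to find $k\ge1$ such that
\begin{equation}\label{eq:half}
\sum_{Q'\in\mathcal Q_k(Q)}\Delta_{f,g}(N(Q'))\le\tfrac12\,\Delta_{f,g}(N(Q))
\end{equation}
for all cells $Q$ and all harmonic $f,g$ of finite energy on $N(Q)$.

Suppose that for every $k$ there is a counterexample $(f_k,g_k)$. Along a subsequence we may assume that $Q$ is fixed. Let $M_k$ be the $2\times2$ matrix of energy measures of this pair, so that $\Delta_{f_k,g_k}^2=\det M_k$. The matrix $M_k(N(Q))$ is invertible, since otherwise both sides of \eqref{eq:half} vanish. A linear change of the pair multiplies both sides by the same factor. So we may assume that $M_k(N(Q))$ is the identity.

Apply \eqref{eq:osc} and Lemma \ref{lem:cpt} on small balls, subtracting constants. Along a further subsequence, $M_k$ converges in total variation on $E$ to a matrix measure $M$, which is locally the energy matrix of a harmonic pair. By Theorem \ref{thm:main}, its density has a kernel almost everywhere. Choose a measurable unit vector field in this kernel and approximate its angle by a continuous function. Given $\varepsilon>0$, we obtain a continuous unit vector field $e$ on $E$ with $\int_E\langle dM\,e,e\rangle<\varepsilon$.

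For each $Q'$, let $e_{Q'}$ be the value of $e$ at a point of $Q'$. A positive semidefinite $2\times2$ matrix $B$ satisfies $\det B\le(\tr B)\langle Be_{Q'},e_{Q'}\rangle$. By the Cauchy--Schwarz inequality and the uniform continuity of $e$,
\begin{align*}
\Bigl(\sum_{Q'}\Delta_{f_k,g_k}(N(Q'))\Bigr)^2&\le\sum_{Q'}\tr M_k(N(Q'))\;\sum_{Q'}\langle M_k(N(Q'))e_{Q'},e_{Q'}\rangle\\
&\le2\cdot9^d\,(\varepsilon+o(1)).
\end{align*}
For small $\varepsilon$ and large $k$, this contradicts the failure of \eqref{eq:half}.
\end{proof}

\subsection{Absence of anisotropy}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Comparable strongly local forms have comparable energy measures \cite{Mosco}. Put $a:=d\Gamma'\langle f_0\rangle/d\nu$, and let $f\in\sF$. At almost every point, the Gram matrices of $(f,f_0)$ for the two forms are comparable, so they have the same kernel. They have rank one, so they are proportional. Hence $\Gamma'\langle f\rangle=a\G f$.

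Now let $d\ge3$ and let $\sE'$ satisfy \eqref{eq:ss}. Suppose that $a$ is not $\nu$-almost everywhere constant. Sets are considered up to $\nu$-null sets.

\emph{Step 1: an invariant partition.}
Every continuous element of $\sF$ has the form $f\circ F_i$ for a continuous $f\in\sF$, obtained by extending it through reflections. So self-similarity of both forms and \ref{E4} give $a\circ F_i=a$. Take a level set $\{a>t\}$ that is neither null nor of full measure. Its images under the isometries of the cube generate a partition $A_1,\dots,A_k$ into sets of positive measure, with $k\ge2$ and $F_i^{-1}(A_j)=A_j$. Each $A_j$ looks the same in all cells, so it defines a subset of $Y$ that is independent of the chart. The group $W$ permutes these subsets.

We say that a function is \emph{carried by} $A$ if its energy measure vanishes outside $A$. The harmonic functions carried by $A_j$ form a linear space. It is closed under $T_n$ and, by Lemma \ref{lem:cpt}, under limits. Put
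\[
V_j:=\{c\in\R^d:\psi_c\text{ is carried by }A_j\}.
\]

\emph{Step 2: each $V_j$ is non-zero.}
Write $A=A_j$. By Lemma \ref{lem:dense}, some harmonic function $f$ has $\G f(A)>0$. Apply Lemma \ref{lem:blow} at a density point of $A$ for $\G f$. The limit is carried by $A$ and is not locally constant. Proposition \ref{prop:nonzero} then gives a real harmonic function $u$ on $Y$, carried by $A$, with $u(0)=0$ and $c:=\partial u\ne0$.

Let $H\le W$ be the stabilizer of $A$. Suppose $\sigma c\neq c$ for some $\sigma\in H$. Then $T_n(u-u\circ\sigma)\to\psi_{c-\sigma^{-1}c}$, and we are done. So assume that $H$ fixes $c$. In particular, $-A\ne A$.

In alternative \eqref{alt1} of Lemma \ref{lem:dich} we have $c\in V_j$. In alternative \eqref{alt2}, the function $g+t\psi_c$ is carried by $A$, and $g-t\psi_c$ is carried by $-A$. So the $W$-invariant function $g$, which has non-zero energy, is carried by $A\cup(-A)$. The orbit of $A$ is therefore $\{A,-A\}$. Then $H$ has index two, and the orbit of $c$ has at most two points. This is impossible, since that orbit spans $\R^d$.

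\emph{Step 3: the $V_j$ are the coordinate axes.}
The subspaces $V_j$ are linearly independent and are permuted by $W$. Since $W$ acts irreducibly, $\R^d=\bigoplus_jV_j$. Consider the orbits of the $V_j$ under the normal abelian subgroup of sign changes. Each orbit spans a coordinate subspace, and the resulting partition of the coordinates is invariant under all permutations. So either its parts are singletons, as we claim, or there is only one orbit.

In the latter case, commutativity implies that some $s_i$ moves every $V_j$. The map $v\mapsto v-s_iv$ has rank one. It is injective on each $V_j$, and it maps $V_j$ into $V_j\oplus s_iV_j$. This forces $\dim V_j=1$ and $k=2$, contrary to $d\ge3$.

\emph{Step 4: a row that ends at a hole.}
We may now assume that $\psi_j$ is carried by $A_j$, and that coordinate reflections preserve each $A_j$. Let $r_j$ be the reflection $x_j\mapsto1-x_j$. On $K$, put
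\[
\chi(x):=\prod_{j=2}^d\psi_j(x/L)\,\psi_j(r_jx/L).
\]
This function is non-negative and has no energy on $A_1$. It vanishes exactly on the faces $\{x_j=0\}$ and $\{x_j=1\}$ with $j\ge2$.

There is a cell of level one with a face on $\Sigma$ such that the maximal row of consecutive cells starting from it in the $x_1$-direction stops before $\{x_1=1\}$. Otherwise, by symmetry, a zero coordinate of an element of $S$ could always be changed arbitrarily. Starting from $0\in S$, we would get $S=\{0,\dots,L-1\}^d$.

Let $R\subseteq Y$ be the image of this row under $x\mapsto x/L$. Define $\varphi$ on $R$ by placing a copy of $\chi$ on the first cell and reflecting it along the row. The function $\psi_1\varphi$ vanishes on the initial face and on the sides of $R$. The relative interior of the final face meets no other cell. Hence $\psi_1\varphi$, extended by zero, belongs to $\sC_c(Y)$. On $R$ we have $\G{\psi_1,\varphi}=0$, because the two energy measures are mutually singular. Thus
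\[
0=\sE(\psi_1,\psi_1\varphi)=\int_R\varphi\,d\G{\psi_1}.
\]
By \ref{E4}, $\psi_1$ has zero energy on the first cell of $R$, and so it is constant there. This is impossible, since it has the sign of $x_1$.
\end{proof}

\subsection{Open problems}
Our proof is linear in two places: the expansion at a vertex and the subtraction of the two conformality relations. It does not apply to the $p$-energies of \cite{MS,AES} when $p\ne2$.

\begin{question}
Do the $p$-energy measures on every generalized Sierpi\'nski carpet admit a scalar weak derivative for all $p\in(1,\infty)$?
\end{question}

Theorem \ref{thm:main} says that the gradients of two harmonic functions are parallel almost everywhere. It does not say that they vanish on the same set.

\begin{question}
Are the energy measures of any two non-constant harmonic functions on a connected open subset of the Menger sponge mutually absolutely continuous?
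\end{question}

\end{document}
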